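\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{sublem}[thm]{Sublemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bM}{\mathbb{M}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\GL}{\mathrm{GL}^+(2,\mathbb{R})}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Res}{Res}

\title[Regular Polygons and Teichm\"uller Curves]{Regular polygons and Teichm\"uller curves in genus zero strata}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{32G15, 37D40, 14H15}

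\begin{document}

\begin{abstract}
We show that a Veech surface of genus $g\ge 3$ in a hyperelliptic component of a stratum is affinely equivalent to a regular polygon or a double regular polygon as soon as its trace field has degree greater than $\frac{g+1}{2}$. This determines the algebraically primitive Teichm\"uller curves in these components in every genus. We also show that $\cH^{hyp}(4)$ contains exactly two nonarithmetic Teichm\"uller curves, and that regular polygons give the only algebraically primitive Teichm\"uller curves in genus zero strata with a zero of order at least three.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A \emph{Veech surface} is a translation surface whose $\GL$ orbit is closed. The image of this orbit in moduli space is a \emph{Teichm\"uller curve}. The trace field of a Veech surface of genus $g$ has degree at most $g$. The surface is \emph{arithmetic} if the degree is one, which means that it covers a torus, and \emph{algebraically primitive} if the degree is $g$. Surfaces in the same $\GL$ orbit are called \emph{affinely equivalent}.

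The first nonarithmetic examples were found by Veech \cite{V}. They are the \emph{regular $k$-gon}, for $k$ even, with opposite sides identified, and the \emph{double regular $k$-gon}. Their trace field is $\mathbb{Q}(\cos\frac{2\pi}{k})$ and they lie in the hyperelliptic components $\cH^{hyp}(2g-2)$ and $\cH^{hyp}(g-1,g-1)$.

Apisa \cite{A1,A2} classified the orbit closures in these components other than the closed orbits. In \cite{A3} he extended the higher rank part of this classification to genus zero strata with at most two zeros, leaving rank one open. Our subject is the closed orbits. The main theorem says that, when the trace field is large, Veech had already found them all.

\begin{thm}\label{T:Main}
Let $(X,\omega)$ be a Veech surface in $\cH^{hyp}(2g-2)$ or $\cH^{hyp}(g-1,g-1)$ with $g\ge3$. If its trace field has degree greater than $\frac{g+1}{2}$, then $(X,\omega)$ is affinely equivalent to the double regular $(2g+1)$-gon, the regular $4g$-gon, or the regular $(4g+2)$-gon.
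\end{thm}

The inequality has to be strict. Every surface in $\cH(2)$ has an unbranched double cover in $\cH^{hyp}(2,2)$, so this component contains infinitely many Teichm\"uller curves with quadratic trace field.

\begin{cor}\label{C:Main}
For $g\ge3$, the algebraically primitive Teichm\"uller curves in hyperelliptic components are exactly those generated by
\begin{enumerate}
\item the double regular $(2g+1)$-gon and the regular $(4g+2)$-gon, when $2g+1$ is prime;
\item the regular $4g$-gon, when $g$ is a power of two.
\end{enumerate}
\end{cor}

\subsection{Orbit closures in $\cH^{hyp}(4)$}

In $\cH^{hyp}(4)$ the hypothesis on the degree is not needed, and we can identify the orbit closure of every surface.

\begin{thm}\label{T:H4}
A translation surface in $\cH^{hyp}(4)$ either has dense orbit or is affinely equivalent to a square-tiled surface, the double regular heptagon, or the regular dodecagon.
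\end{thm}

\subsection{Teichm\"uller curves in genus zero}

Whenever $X$ is hyperelliptic, $\omega^2$ descends to a quadratic differential $q$ on the sphere. The hyperelliptic components are the case in which $q$ has a single zero. The next result allows any number of zeros.

\begin{thm}\label{T:GenusZero}
Let $(X,\omega)$ be an algebraically primitive Veech surface with $X$ hyperelliptic. If $q$ has a zero of order at least three, then $q$ has no other zero and $(X,\omega)$ is affinely equivalent to one of the surfaces in Corollary \ref{C:Main}.
\end{thm}

For $g\ge4$ this includes every stratum considered in \cite{A3}. Our method does not reach the strata in which all zeros of $q$ have order one or two. These include the genus two strata, and in $\cH(2)$ the conclusion is false.

\subsection{Outline of the proofs}

Along a Teichm\"uller disk with parameter $\tau$, put a zero of $q$ at infinity and let $e_j(\tau)$ be the other singularities. The plan is to show that, in a suitable coordinate, all the points $(e_j,e_j')$ lie on a single conic.

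In Section \ref{S:Poles} we recall how the poles of the functions $\omega^\sigma/\omega$ are controlled, where $\omega^\sigma$ is a Galois conjugate of $\omega$. In Section \ref{S:Conservation} we apply the Picard-Fuchs operator of $\omega^\sigma$ to its incomplete integrals. This gives an equation, quadratic in $e_j'$, that is shared by all the singularities. It also gives a conservation law for products of the functions $\omega^\sigma/\omega$.

In a hyperelliptic component these functions are orthogonal polynomials. If there are more than $\frac{g+1}{2}$ of them, then two have consecutive degrees, and in Section \ref{S:Components} we show that such a pair produces the conic. In Section \ref{S:Strata} we use the conservation law to produce the conic in the setting of Theorem \ref{T:GenusZero}.

In Section \ref{S:Polygons} we show that the conic is independent of $\tau$ after a change of time. The motion of the singularities can then be integrated, and an analysis of their collisions shows that they are the roots of a shifted Chebyshev polynomial.

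\subsection{History}

\subsubsection*{Genus two}
Calta \cite{Ca} and McMullen \cite{Mc1} found infinitely many nonarithmetic Teichm\"uller curves in $\cH(2)$. McMullen \cite{Mc2} proved that the regular decagon gives the only one in $\cH(1,1)$.

\subsubsection*{Finiteness}
Finiteness of algebraically primitive Teichm\"uller curves was proved by M\"oller \cite{M3} in $\cH^{hyp}(g-1,g-1)$, by Matheus-Wright \cite{MW} in $\cH(2g-2)$ for odd primes $g$, and by Bainbridge-Habegger-M\"oller \cite{BHM} in genus three. Eskin-Filip-Wright \cite{EFW} proved finiteness in each genus for trace fields of degree at least three. Finiteness of nonarithmetic curves in $\cH^{hyp}(4)$ follows from \cite{MW,NW}. These theorems do not list the curves.

\subsubsection*{Classification}
Bainbridge-M\"oller \cite{BM} gave computer evidence that the heptagon is the only algebraically primitive example in $\cH^{hyp}(4)$. Winsor \cite{Wi} showed that the regular $14$-gon is the only one in $\cH^{hyp}(2,2)$. We recall, but have not been able to consult, a preprint of M.~Lee on algebraically primitive curves in $\cH^{hyp}(g-1,g-1)$, and we claim no priority for that case of Corollary \ref{C:Main}. The threshold in Theorem \ref{T:Main} is the same as the one in the high rank theorem of Apisa-Wright \cite{AW}, with degree in place of rank, although the proofs are unrelated.

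\subsubsection*{Techniques}
The filtration in Section \ref{S:Poles} is due to Yu-Zuo \cite{YZ}, following Chen-M\"oller \cite{CM}. It was used to locate the zeros of conjugate forms in \cite{BHM}. Applying a Picard-Fuchs operator to an incomplete integral is an idea of Fuchs and Manin \cite{Ma}. Equation \eqref{E:Pearson} is the Pearson equation from the theory of classical orthogonal polynomials. The description of Veech's curves by Chebyshev polynomials appears in Lochak \cite{Lo}.

\section{The poles of eigenfunctions}\label{S:Poles}

Throughout, $(X,\omega)$ is a Veech surface of genus $g\ge2$ with $X$ hyperelliptic. For $\tau$ in the upper half-plane set $\omega_\tau=\operatorname{Re}\omega+\tau\operatorname{Im}\omega$. This defines a holomorphic family of hyperelliptic translation surfaces $(X_\tau,\omega_\tau)$ whose periods are affine functions of $\tau$. We usually omit $\tau$ from the notation.

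Let $\Sigma$ be the set of zeros and poles of $q$, let $d_p$ be the order of $p\in\Sigma$, and let $d$ be the largest order. The map from $X$ to the sphere is branched over the points of odd order. The number of poles is four more than the sum of the orders of the zeros.

Let $\cV$ be a finite cover of the Teichm\"uller curve over which the family is defined, the points above $\Sigma$ are labelled, and the monodromy at the cusps is unipotent. Let $\pi$ be the stable family over the completion of $\cV$ and let $E=\pi_*\omega_\pi$ be the Hodge bundle. We will use the following known facts.

\begin{enumerate}
\item[(F1)] (M\"oller \cite{M1}.) The variation of Hodge structure on $H^1$ is an orthogonal direct sum $\bigoplus_\sigma\bL^\sigma\oplus\bM$. Here $\sigma$ ranges over the embeddings of the trace field, and the $\bL^\sigma$ are the Galois conjugates of the rank two system that contains $\omega$. They are irreducible over $\bC$ and pairwise non-isomorphic. The bundle $E$ splits accordingly.
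\item[(F2)] (M\"oller \cite{M2}.) The difference of two zeros of $\omega$ is torsion in the factor of the Jacobian that corresponds to $\bigoplus_\sigma\bL^\sigma$.
\item[(F3)] (Chen-M\"oller \cite{CM}, Eskin-Kontsevich-Zorich \cite{EKZ}.) Let $\delta>0$ be the degree of the line subbundle of $E$ spanned by $\omega$. A zero of $\omega$ of order $m$ defines a section $s$ of $\pi$ that avoids the nodes and has $\deg s^*\omega_\pi=\frac{\delta}{m+1}$. Moreover,
\[ \deg E=\frac{\delta}{4}\sum_{d_p\text{ odd}}\frac1{d_p+2}. \]
\end{enumerate}

\begin{defn}
Let $\varphi$ be a rational function on the sphere whose poles are at zeros of $q$. Let $k_p\ge0$ be the order of its pole at $p$. The \emph{weight} of $\varphi$ is
\[ \wt\varphi=\max_p\frac{2k_p}{d_p+2}. \]
Let $\cA_a$ be the space of functions of weight at most $a$.
\end{defn}

Note that $\wt(\varphi\psi)\le\wt\varphi+\wt\psi$. The holomorphic forms on $X$ are exactly the forms $\varphi\omega$ with $\wt\varphi<1$.

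\begin{defn}
An \emph{eigenfunction} is a function $f$ such that $f\omega$ spans the $(1,0)$-part of some $\bL^\sigma$. If $(X,\omega)\in\cH^{hyp}(4)$ has quadratic trace field, then $\bM$ has rank two, and in this case only we allow $\bM$ in place of $\bL^\sigma$.
\end{defn}

The next lemma follows from \cite{YZ}. We include the short proof.

\begin{lem}\label{L:HN}
For $a<1$, the space $\cA_a\omega$ is the direct sum of its intersections with the summands in \textup{(F1)}. If $f$ is an eigenfunction, then the line subbundle of $E$ spanned by $f\omega$ has degree $(1-\wt f)\delta>0$.
\end{lem}

\begin{proof}
Let $E_a\subseteq E$ be the subbundle with fiber $\cA_a\omega$ over $\cV$. Then $E_0$ is a line bundle of degree $\delta$. For $a>0$ the rank of $E_a/E_{<a}$ is the number of zeros $p$ with $a=\frac{2j}{d_p+2}$ for an integer $j$.

Choose a zero of $\omega$ above each such $p$. If it has order $m$, then the forms in $E_a$ vanish there to order at least $k$, where $k+1=(1-a)(m+1)$. Their leading coefficients lie in $(s^*\omega_\pi)^{k+1}$. So $E_a/E_{<a}$ injects into a direct sum of line bundles of degree $(1-a)\delta$, and the two have the same rank. Hence
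\[ \frac{\deg E}{\delta}\le1+\sum_{d_p>0}\ \sum_{j=1}^{\lceil d_p/2\rceil}\Big(1-\frac{2j}{d_p+2}\Big). \]
The inner sum is $\frac{d_p}4$ for $d_p$ even and $\frac{d_p}4+\frac1{4(d_p+2)}$ for $d_p$ odd. By (F3), equality holds, so all the injections are isomorphisms.

It follows that $(E_a)$ is the Harder-Narasimhan filtration of $E$. It is therefore preserved by the projection onto any direct summand, which is the first claim. The line spanned by $f\omega$ is a direct summand of the semistable bundle $E_a/E_{<a}$ with $a=\wt f$, which gives the second.
\end{proof}

\section{A conservation law}\label{S:Conservation}

Let $\tau$ range over a small disk $U$, which we shrink when necessary. Choose a coordinate $x$ on the sphere, depending holomorphically on $\tau$, with a zero of order $d$ at infinity. If $e_j(\tau)$ are the finite points of $\Sigma$, then
\[ q=u^2dx^2,\qquad u=c(\tau)\prod_j(x-e_j)^{d_j/2}. \]
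The symbol $\partial_\tau$, or a subscript $\tau$, denotes the derivative at fixed $x$. All functions depend holomorphically on $\tau$. We write $\cP_k$ for the polynomials in $x$ of degree at most $k$.

Near $p\in\Sigma$ let $z_p=\int_pu\,dx$. Then $z_p=t^{(d_p+2)/2}$ for a local coordinate $t$ that is holomorphic in $\tau$ as well. The derivative in $\tau$ at fixed $t$ is
\[ D_p=\partial_\tau+v_p\partial_x,\qquad v_p=-\frac{\partial_\tau z_p}{u}. \]
The vector field $v_p\partial_x$ is holomorphic near $p$. If $p=e_j$ then $v_p(e_j)=e_j'$, and at infinity $v_\infty=O(x)$.

\begin{defn}
For a rational function $\varphi$ with poles in $\Sigma$, set
\[ B(\varphi)=\sum_{p\in\Sigma}\Res_p\varphi\,v_pu^2dx,\qquad C(\varphi)=\sum_{p\in\Sigma}\Res_p\varphi\,v_p^2u^2dx. \]
\end{defn}

We will repeatedly use that a rational form which has its poles in $\Sigma$, and does not depend on $p$, contributes zero to such a sum.

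\begin{lem}\label{L:KS}
Let $f$ be an eigenfunction. Then $B(f\psi)=0$ if $\psi$ is an eigenfunction for another summand or if $\wt\psi<\wt f$. Moreover, $B(f^2)$ is not identically zero.
\end{lem}

\begin{proof}
Let $F_p=\int_pfu\,dx$. The derivative of the cohomology class $[f\omega]$ is represented by $(fu)_\tau dx$. This is a form of the second kind on $X$, with local primitive
\[ \partial_\tau F_p=D_pF_p-v_pfu, \]
and $D_pF_p$ is holomorphic on $X$. By the residue formula for the cup product, the pairing of $[f\omega]'$ with a holomorphic form $\psi\omega$ is a fixed nonzero multiple of $B(f\psi)$. The first claim now follows from (F1) and Lemma \ref{L:HN}.

If $B(f^2)$ vanished identically, then $[f\omega]'$ would be proportional to $[f\omega]$. The line spanned by $f\omega$ would be flat and unitary, and so of degree zero. This contradicts Lemma \ref{L:HN}.
\end{proof}

Shrink $U$ so that each $B(f^2)$ is nowhere zero. Then $[f\omega]$ and $[f\omega]'$ are a basis of a rank two flat bundle, so $[f\omega]$ satisfies a second order linear equation. Multiplying $f$ by a function of $\tau$ removes the first order term. From now on every eigenfunction is normalized so that
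\begin{equation}\label{E:PF}
[f\omega]''+b(\tau)[f\omega]=0.
\end{equation}
The constant function $1$ is an eigenfunction, with $b=0$.

\begin{lem}\label{L:Web}
The quotient $N_0=\partial_\tau^2z_p/u$ is a rational function with poles in $\Sigma$ that does not depend on $p$. For each eigenfunction $f$ there is a rational function $M$ with poles in $\Sigma$ such that, for every $p\in\Sigma$,
\begin{equation}\label{E:Web}
D_p^2F_p+bF_p=uW_p,\qquad\text{where}\quad W_p:=f_xv_p^2+2f_\tau v_p+M.
\end{equation}
If $f$ has a pole of order at most $k\ge0$ at $p$, then the vector field $W_p\partial_x$ has order at least $1-k$ at $p$.
\end{lem}

\begin{proof}
Let $F$ be the multivalued primitive of $f\omega$ on $X$, based at a point above a pole of $q$. Any branch of $F$ differs from $F_p$ by the integral of $f\omega$ over a rational cycle that does not depend on $\tau$. If $d_p$ is odd, this holds because differences of Weierstrass points are $2$-torsion. If $d_p$ is even, it follows from (F2) applied to the two points above $p$, since $f\omega$ is odd under the hyperelliptic involution. (In $\cH^{hyp}(4)$ every $d_p$ is odd, so (F2) is not needed for $\bM$.)

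By \eqref{E:PF}, $(\partial_\tau^2+b)F$ is therefore a single-valued meromorphic function on $X$, and it agrees with $(\partial_\tau^2+b)F_p$ near $p$. It is odd, so it equals $Nu$ for a rational function $N$ with poles in $\Sigma$. Taking $f=1$ gives the first claim.

We have $D_pF_p=\partial_\tau F_p+f\,v_pu$ and
\[ D_p(v_pu)=-D_p\partial_\tau z_p=-N_0u-v_pu_\tau. \]
Applying $D_p$ once more gives
\[ D_p^2F_p=\partial_\tau^2F_p-fN_0u+u(2f_\tau v_p+f_xv_p^2). \]
This is \eqref{E:Web} with $M=N-fN_0$.

Finally, $F_p$ is $z_pt^{-k}$ times a holomorphic function of $(t,\tau)$. Since $D_p$ annihilates $t$, the same is true of $uW_p$. The last claim follows because $(z_p/u)\partial_x$ is a constant multiple of $t\partial_t$.
\end{proof}

The main result of this section is the following.

\begin{prop}\label{P:Conservation}
For every rational function $\varphi$ with poles in $\Sigma$,
\begin{equation}\label{E:Derivative}
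\frac{d}{d\tau}B(\varphi)=B(\varphi_\tau)+\tfrac12C(\varphi_x).
\end{equation}
If $f$ is an eigenfunction and $\wt f+\wt\psi<2$, then
\begin{equation}\label{E:Transport}
B(\psi f_\tau)+\tfrac12C(\psi f_x)=0.
\end{equation}
Consequently, if $f_1,\dots,f_r$ are eigenfunctions, not necessarily distinct, whose weights sum to less than two, then $B(f_1\cdots f_r)$ is independent of $\tau$.
\end{prop}

\begin{proof}
Write $z$ for $z_p$, so that $B(\varphi)=-\sum\Res\varphi z_\tau z_x\,dx$. Its derivative has three terms. The first is $B(\varphi_\tau)$. The second involves $\varphi z_{\tau\tau}z_x=\varphi N_0u^2$, so it is zero. The third is
\[ -\tfrac12\sum\Res\varphi\,(z_\tau^2)_x\,dx=\tfrac12\sum\Res\varphi_xz_\tau^2\,dx=\tfrac12C(\varphi_x). \]
This proves \eqref{E:Derivative}.

Suppose that $f$ and $\psi$ have poles of orders $k$ and $k'$ at $p$. By Lemma \ref{L:Web}, the form $\psi W_pu^2dx$ has order at least $d_p+1-k-k'$ at $p$. This is nonnegative, because $k+k'<d_p+2$. Summing its residues over $p$ and discarding the term $\psi Mu^2dx$ gives \eqref{E:Transport}. The last claim follows from the two identities and the Leibniz rule.
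\end{proof}

\subsection{Conics}

\begin{defn}\label{D:Conic}
We say that $(X,\omega)$ \emph{carries a conic} if, for some choice of $U$ and $x$ as above, there is a holomorphic family $\Delta\in\cP_2$ with
\[ (e_j')^2=\Delta(e_j)\qquad\text{for all $j$ and all $\tau\in U$}. \]
The conic is \emph{admissible} if, for every $\tau\in U$, no nonzero $R\in\cP_2$ satisfies $B(R\,\cP_{d-1})=0$.
\end{defn}

\begin{lem}\label{L:Wave}
Suppose that $(X,\omega)$ carries a conic. Then $C$ vanishes on $\cP_d$, and the restriction of $B$ to $\cP_{d+1}$ is independent of $\tau$. Moreover, there is a holomorphic family $\Lambda\in\cP_1$ such that, for all $p$,
\begin{equation}\label{E:Wave}
\partial_\tau^2z_p=(\Delta u)_x+\Lambda u.
\end{equation}
\end{lem}

\begin{proof}
Let $\psi\in\cP_d$. The form $\psi(v_p^2-\Delta)u^2dx$ is holomorphic at each finite $p$, since $v_p^2-\Delta$ vanishes there. It is holomorphic at infinity since $u^2=O(x^{-d-4})$. So $C(\psi)=0$, and \eqref{E:Derivative} gives the claim about $B$.

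From $\partial_\tau z_p=-v_pu$ we get $\partial_\tau^2z_p=-(v_p)_\tau u+v_p(v_pu)_x$. Hence $N_0-v_p^2u_x/u$ is holomorphic at each finite $p$, and $N_0=O(x)$ at infinity. The function $\Lambda:=N_0-(\Delta u)_x/u$ thus has no finite pole and is $O(x)$.
\end{proof}

\section{Conics in hyperelliptic components}\label{S:Components}

This section is devoted to the following result.

\begin{prop}\label{P:Components}
Suppose that $(X,\omega)$ satisfies the hypotheses of Theorem \ref{T:Main} or is a nonarithmetic Veech surface in $\cH^{hyp}(4)$. Then it carries an admissible conic.
\end{prop}

Here $q$ has a single zero, of order $d\in\{2g-3,2g-2\}$, and $u^2=c^2/P$ with $P=\prod_{j=1}^{d+4}(x-e_j)$. The functions of weight less than one form $\cP_{g-1}$. Equation \eqref{E:Transport} holds for polynomials $\psi$ with $\deg f+\deg\psi\le d+1$.

Under either hypothesis there are more than $\frac{g+1}2$ eigenfunctions, and in particular at least three. By Lemma \ref{L:HN} their degrees are distinct elements of $\{0,\dots,g-1\}$. So there are eigenfunctions $f$ and $\hat f$ of consecutive degrees $m$ and $m+1$. By Lemma \ref{L:KS},
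\begin{equation}\label{E:Orth}
B(f\,\cP_{m-1})=0,\qquad B(\hat f\,\cP_m)=0,\qquad B(f\psi)\ne0\ \text{ if }\deg\psi=m.
\end{equation}

\begin{lem}\label{L:Hankel}
The polynomials $f$ and $\hat f$ are coprime, and the pairing $(\varphi,\psi)\mapsto B(\varphi\psi)$ is nondegenerate on $\cP_m$.
\end{lem}

\begin{proof}
Suppose that $f=GA$ and $\hat f=G\hat A$ with $k=\deg G\ge1$. Then $x^{k-1}\hat Af=x^{k-1}A\hat f$. By \eqref{E:Orth}, $B$ is nonzero on the left side and zero on the right, which is absurd.

Let $\varphi\ne0$ lie in the kernel of the pairing. Since $\cP_{m+1}=\cP_m\oplus\bC\hat f$, we have $B(\varphi\,\cP_{m+1})=0$. So if $\deg\varphi<m$, then $x\varphi$ also lies in the kernel. The kernel therefore contains a polynomial of degree $m$, contrary to \eqref{E:Orth}.
\end{proof}

\begin{lem}\label{L:Gauge}
The coordinate $x$ can be chosen so that $C$ vanishes on $\cP_d$.
\end{lem}

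\begin{proof}
If $m=0$, take $x=\hat f$ and apply \eqref{E:Transport}. Suppose now that $m\ge1$.

\begin{sublem}
The coordinate can be chosen so that $C$ vanishes on $\cP_{2m}$.
\end{sublem}

\begin{proof}
Let $\psi\in\cP_{m-1}$ be independent of $\tau$. Differentiating $B(f\psi)=0$ by \eqref{E:Derivative} and subtracting \eqref{E:Transport} gives $C(f\psi_x)=0$. The same argument applies to $\hat f$. So $C$ annihilates
\[ K=f\,\cP_{m-2}+\hat f\,\cP_{m-1}. \]
By coprimality, $\cP_{2m}=f\,\cP_m\oplus\hat f\,\cP_{m-1}$. Hence $K$ has codimension two in $\cP_{2m}$.

By \eqref{E:Orth}, the functionals $\varphi\mapsto B(\varphi)$ and $\varphi\mapsto B(x\varphi)$ also annihilate $K$. Evaluating them on $x^{m-1}f$ and $x^mf$ shows that they are independent. So there is a holomorphic family $r\in\cP_1$ with
\[ C(\varphi)+2B(r\varphi)=0\qquad\text{for all }\varphi\in\cP_{2m}. \]

Choose $\alpha(\tau)\ne0$ and $\beta(\tau)$ with $\alpha'x+\beta'=\alpha r$, and replace $x$ by $\alpha x+\beta$. This replaces $v_p$ by $\alpha(v_p+r)$ and $u$ by $u/\alpha$. The term $\varphi r^2u^2dx$ does not depend on $p$, so $C(\varphi)$ is replaced by $\alpha\big(C(\varphi)+2B(r\varphi)\big)$.
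\end{proof}

In this coordinate, \eqref{E:Transport} gives $B(\psi f_\tau)=0$ for all $\psi\in\cP_m$. Since $f_\tau\in\cP_m$, Lemma \ref{L:Hankel} gives $f_\tau=0$. Now \eqref{E:Transport} says that $C$ vanishes on $f_x\cP_{d+1-m}$. It also vanishes on $\cP_{m-2}$. By division with remainder these two spaces span $\cP_d$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:Components}]
Use the coordinate of Lemma \ref{L:Gauge}. For $\psi\in\cP_d$ there is no residue at infinity in $C(\psi)$, so
\[ \sum_{j=1}^{d+4}\frac{\psi(e_j)}{P_x(e_j)}\,(e_j')^2=0. \]
These are $d+1$ independent linear conditions on the vector $((e_j')^2)_j\in\bC^{d+4}$. By the residue theorem they are satisfied by $(\Delta(e_j))_j$ for each $\Delta\in\cP_2$. Counting dimensions, there are no other solutions. So $(X,\omega)$ carries a conic.

Suppose that $B(R\,\cP_{d-1})=0$ for some nonzero $R\in\cP_2$. Since $2g-4\le d-1$, the space $R\,\cP_{g-3}$ lies in the kernel of the pairing $B(\varphi\psi)$ on $\cP_{g-1}$. This pairing then has rank at most two. But there are at least three eigenfunctions, so its rank is at least three by Lemma \ref{L:KS}. Hence the conic is admissible.
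\end{proof}

\section{Conics in general genus zero strata}\label{S:Strata}

In this section $(X,\omega)$ is algebraically primitive and $d\ge3$. The eigenfunctions $f_0=1,f_1,\dots,f_{g-1}$ are then a basis of the functions of weight less than one, orthogonal for the pairing $B(\varphi\psi)$.

\begin{prop}\label{P:Strata}
Under these hypotheses, $(X,\omega)$ carries an admissible conic.
\end{prop}

\begin{lem}\label{L:Flat}
Let $G$ be a holomorphic subbundle of rank $r$ of the Hodge bundle over $\cV$. Suppose that over $U$ it has a frame $\alpha_1,\dots,\alpha_r$ such that each $[\alpha_i]''$ is a combination of the $[\alpha_j]$ with holomorphic coefficients. Then $G$ is spanned by $r$ of the forms $f_i\omega$.
\end{lem}

\begin{proof}
Fix $\tau_0\in U$. The classes $[\alpha_i](\tau)$ solve a linear second order system, so they stay in the span of the $2r$ classes $[\alpha_j](\tau_0)$ and $[\alpha_j]'(\tau_0)$. By analytic continuation, the fibers of $G$ over the whole upper half-plane span a subspace of $H^1(X;\bC)$ of dimension at most $2r$. This subspace is invariant under monodromy. By (F1) it is a sum of at most $r$ of the $\bL^\sigma$, so its $(1,0)$-part is $G$.
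\end{proof}

\begin{lem}\label{L:DegreeOne}
Some eigenfunction has exactly one pole. This pole is simple and lies at a zero of order $d$.
\end{lem}

\begin{proof}
Let $Z$ be the set of zeros of order $d$, let $s=|Z|$, and let $a=\frac2{d+2}\le\frac25$. The space $\cA_a$ consists of the functions with at most simple poles on $Z$ and no other poles. By Lemma \ref{L:HN} we may suppose that it has basis $f_0,\dots,f_s$. There is nothing to prove if $s=1$, so let $s\ge2$.

\begin{sublem}
The coordinate $x$ can be chosen so that $f_1,\dots,f_s$ are independent of $\tau$.
\end{sublem}

\begin{proof}
For $i,j\le s$ the product $f_if_j$ has weight at most $2a<1$, so
\[ f_if_j=\sum_k\frac{B(f_if_jf_k)}{B(f_k^2)}f_k. \]
The coefficients are constant by Proposition \ref{P:Conservation}. Hence the linear relations among these products do not depend on $\tau$. The map $[f_0:\cdots:f_s]$ embeds the sphere as a rational normal curve, and such a curve is cut out by quadrics. So the image does not depend on $\tau$, and neither does the image of $Z$. Take for $x$ a fixed coordinate on this curve with a point of $Z$ at infinity.
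\end{proof}

Let $b_i$, $M_i$, $F_{i,p}$ and $W_{i,p}$ be the data of Lemma \ref{L:Web} for $f_i$, where $1\le i\le s$. Now $W_{i,p}=(f_i)_xv_p^2+M_i$. Therefore
\[ W_{i,p}(f_j)_x-W_{j,p}(f_i)_x=M_i(f_j)_x-M_j(f_i)_x \]
is a rational function that does not depend on $p$. By Lemma \ref{L:Web} it has at most double poles on $Z$ and vanishes on $\Sigma-Z$. Since $q$ has more than $2s$ poles, it is zero.

Thus $Y_p:=W_{i,p}/(f_i)_x$ does not depend on $i$. If $p\in Z$ is finite, then choosing an $f_i$ with a pole at $p$ shows that $Y_p$ vanishes there.

There are constants $\beta_i$ such that $f=\sum_{i=1}^s\beta_if_i$ equals $x$ plus a constant. Summing \eqref{E:Web} gives
\[ D_p^2\Big(\sum\beta_iF_{i,p}\Big)+\sum\beta_ib_iF_{i,p}=uY_p. \]
At a finite point $p\in Z$ the function $f$ is holomorphic, so the first term is $O(z_p)$. The right side is also $O(z_p)$. Hence $\sum\beta_ib_if_i$ has no pole at $p$. Its only possible pole is at infinity, so it is a multiple of $f$.

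This shows that $[f\omega]''$ is a multiple of $[f\omega]$. The functions in the span of $f_1,\dots,f_s$ that have a pole only at the chosen zero define a line bundle over $\cV$. By Lemma \ref{L:Flat}, $f$ is an eigenfunction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:Strata}]
Take the eigenfunction of Lemma \ref{L:DegreeOne} as the coordinate $x$. For this eigenfunction $W_p=v_p^2+M$. By Lemma \ref{L:Web}, $W_p$ vanishes at each finite $p$ and $W_\infty=O(x^2)$. So $\Delta=-M$ belongs to $\cP_2$ and $(e_j')^2=\Delta(e_j)$.

Differentiating \eqref{E:Wave} in $x$ gives $u_{\tau\tau}=(\Delta u)_{xx}+(\Lambda u)_x$. Let $\varphi\in\cP_2$ be independent of $\tau$. The form $\varphi\omega$ is holomorphic since $d\ge3$, and integration by parts gives
\[ [\varphi\omega]''=[(\Delta\varphi_{xx}-\Lambda\varphi_x)\omega]. \]
So Lemma \ref{L:Flat} applies to the bundle with fiber $\cP_2\,\omega$, and $\cP_2$ is spanned by three eigenfunctions. The pairing $B(\varphi\psi)$ is therefore nondegenerate on $\cP_2$. Since $\cP_2\subseteq\cP_{d-1}$, the conic is admissible.
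\end{proof}

\section{From conics to regular polygons}\label{S:Polygons}

\begin{prop}\label{P:Polygons}
Suppose that $d\ge3$ and that $(X,\omega)$ is nonarithmetic and carries an admissible conic. Then it is affinely equivalent to a regular polygon or a double regular polygon.
\end{prop}

We keep these hypotheses for the rest of the section. Note that $q$ has at least seven poles.

\subsection{The equations of motion}

\begin{lem}\label{L:Fixed}
The pair $(\Delta,\Lambda)$ is a function of $\tau$ times a fixed pair $(\Delta_0,\Lambda_0)$ with $\Delta_0\ne0$.
\end{lem}

\begin{proof}
Fix $\psi\in\cP_d$ and write $z$ for $z_p$. By Lemma \ref{L:Wave}, $C(\psi)=\sum\Res\psi z_\tau^2\,dx$ vanishes for all $\tau$. Differentiate this identity, substitute \eqref{E:Wave}, and integrate by parts:
\[ 0=\sum\Res\big(-\psi_x\Delta\,z_\tau u-\psi\Delta\,uu_\tau+\psi\Lambda\,z_\tau u\big)\,dx. \]
The middle term is rational and independent of $p$, and $z_\tau u=-v_pu^2$. Therefore
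\begin{equation}\label{E:Pearson}
B(\Delta\psi_x)=B(\Lambda\psi)\qquad\text{for all }\psi\in\cP_d.
\end{equation}

Since $B$ is constant on $\cP_{d+1}$, this is a linear system for $(\Delta,\Lambda)$ whose coefficients do not depend on $\tau$. Taking $\psi=1$ gives $B(\Lambda)=0$, which confines $\Lambda$ to a line because $B(1)\ne0$. By admissibility, a solution with $\Lambda=0$ has $\Delta=0$. So the space of solutions has dimension at most one.

If $\Delta$ vanished identically, then the $e_j$ would be constant and so would $X_\tau$. This does not happen on a Teichm\"uller disk.
\end{proof}

After shrinking $U$ we can absorb the function of $\tau$ into a new time variable $\sigma$. A dot will denote $d/d\sigma$. Set $y_j=\dot e_j$. Then
\begin{equation}\label{E:Motion}
y_j^2=\Delta_0(e_j),\qquad\ddot u+\gamma(\sigma)\dot u=(\Delta_0u)_{xx}+(\Lambda_0u)_x
\end{equation}
for some function $\gamma$. After a constant affine change of $x$ and a rescaling of $\sigma$, the polynomial $\Delta_0$ is one of four. The nonconstant solutions of the first equation are as follows.
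\[
\begin{array}{c|cccc}
\Delta_0&1&x^2&4x&1-x^2\\ \hline
e_j&a_j\pm\sigma&a_j\exp(\pm\sigma)&(\sigma+\theta_j)^2&\cos(\sigma+\theta_j)
\end{array}
\]
Call $e_j$ \emph{moving} if it is nonconstant and \emph{stationary} otherwise. Stationary points are roots of $\Delta_0$, so there are at most two. Every $e_j$ is an entire function of $\sigma$.

Set $w_j=-d_j/2$, so that $w_j=\frac12$ exactly at the poles of $q$. Then
\[ \frac{\dot u}u=\frac{\dot c}c+\sum_j\frac{w_jy_j}{x-e_j},\qquad\frac{u_x}u=-\sum_j\frac{w_j}{x-e_j}. \]
Divide the second equation of \eqref{E:Motion} by $u$, take the residue at $e_i$, and divide by $w_i$. With $\Gamma=\gamma+2\dot c/c$, the result is
\begin{equation}\label{E:Particle}
\dot y_i+\Gamma y_i-2y_i\sum_{j\ne i}w_j\frac{y_i-y_j}{e_i-e_j}=(w_i-1)\Delta_0'(e_i)-\Lambda_0(e_i).
\end{equation}
For any one moving $e_i$, this equation extends $\Gamma$ to a meromorphic function on $\bC$. All the equations \eqref{E:Particle} then hold on $\bC$ by analytic continuation.

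\subsection{Collisions}

Say that $e_i$ and $e_j$, with $i\ne j$, \emph{collide} at $\sigma_0\in\bC$ if $e_i(\sigma_0)=e_j(\sigma_0)$ and $y_i(\sigma_0)\ne0$. By uniqueness for the equation $\dot e^2=\Delta_0(e)$, we then have $y_j(\sigma_0)=-y_i(\sigma_0)$, and no third point has the same position at that time.

\begin{lem}\label{L:Collision}
Suppose that $e_i$ and $e_j$ collide at $\sigma_0$. Then every $e_k$ with $y_k(\sigma_0)\ne0$ collides with another point at $\sigma_0$, and $w_k=w_i$.
\end{lem}

\begin{proof}
Let $y_k(\sigma_0)\ne0$ and consider \eqref{E:Particle} for $e_k$. If $e_k$ collides with $e_l$, then $\Gamma$ has a simple pole at $\sigma_0$ with residue $2w_l\ne0$. If $e_k$ collides with nothing, then $\Gamma$ is holomorphic at $\sigma_0$. Since $\Gamma$ does not depend on $k$, every such $e_k$ has a partner and all partners have the same weight. Each of these points is the partner of its own partner, so the claim follows.
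\end{proof}

\begin{lem}\label{L:Cosine}
We have $\Delta_0=1-x^2$. The moving points are poles of $q$, and they are the points $\cos(\sigma+\theta+\frac{2\pi j}m)$, $j\in\bZ/m\bZ$, for some $\theta\in\bC$ and $m\ge5$.
\end{lem}

\begin{proof}
Suppose first that $\Delta_0$ is $1$ or $x^2$. Let $A_+$ and $A_-$ be the sets of constants $a_j$ for the two signs. Both are nonempty, since otherwise $\Sigma$ would move by affine maps and $X_\tau$ would be constant. Any $a\in A_+$ and $a'\in A_-$ give points that collide at some time. By Lemma \ref{L:Collision}, all the moving points collide in pairs at that time and have equal weights. In particular they are all poles.

If $\Delta_0=1$, this gives $A_-=A_++a'-a$ for all such $a$ and $a'$. Both sets are then singletons, which is impossible as there are at least seven poles.

If $\Delta_0=x^2$, it gives $A_-=(a'/a)A_+$. Both sets are then cosets of the group of $m$th roots of unity for some $m$, and
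\[ q=\frac{c^2x^{k}\,dx^2}{(x^m-\alpha(\sigma))(x^m-\beta(\sigma))},\qquad(k+2)+(d+2)=2m, \]
where $k\ge-1$. Rotation by a primitive $m$th root of unity $\zeta$ permutes the vector fields $v_p\partial_x$ and multiplies $q$ by $\zeta^{k+2}$. Since $B(1)\ne0$, it follows that $m$ divides $k+2$, and so $k+2=m$. Then $q$ is the pullback by $x^m$ of a differential in $\cQ(-1^4)$. So $(X,\omega)$ is arithmetic, a contradiction.

Now let $\Delta_0$ be $4x$ or $1-x^2$. Let $\Theta$ be the set of constants $\theta_j$, taken in $\bC$ or in $\bC/2\pi\bZ$ respectively. It has at least five elements. Two distinct moving points $e_i$ and $e_j$ collide at $\sigma_0=-\frac12(\theta_i+\theta_j)$. So all moving points have the same weight and are poles.

Moreover, the reflection $\theta\mapsto\theta_i+\theta_j-\theta$ preserves $\Theta$. Indeed, it fixes $\theta_k$ if $y_k(\sigma_0)=0$, and otherwise it sends $\theta_k$ to the constant of the point that collides with $e_k$. Composing two such reflections shows that $\Theta$ is invariant under translation by the difference of any two of its elements. So $\Theta$ is a coset of a finite subgroup. This is impossible in $\bC$, and in $\bC/2\pi\bZ$ it is the assertion of the lemma.
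\end{proof}

\begin{lem}\label{L:Stationary}
Every stationary point is a pole of $q$.
\end{lem}

\begin{proof}
For moving points, $\frac{y_i-y_j}{e_i-e_j}=\cot\big(\sigma+\frac{\theta_i+\theta_j}2\big)$. The sum of these cotangents over all moving $e_j$, including $j=i$, is $S=m\cot m(\sigma+\theta)$, which does not depend on $i$. So for a moving $e_i$, equation \eqref{E:Particle} reads
\[ (\Gamma-S)y_i+L(e_i)=0,\qquad L(x):=\Lambda_0(x)-3x-2\sum_kw_k\frac{1-x^2}{x-e_k}, \]
where $k$ ranges over the stationary points. Since $e_k=\pm1$, we have $L\in\cP_1$. The $m\ge5$ points $(e_i,y_i)$ of the circle $x^2+y^2=1$ are not collinear, so $L=0$.

Evaluating at a stationary point gives $\Lambda_0(e_k)=(3-4w_k)e_k$. On the other hand, \eqref{E:Particle} for $e_k$ gives $\Lambda_0(e_k)=(2-2w_k)e_k$. Hence $w_k=\frac12$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:Polygons}]
Let $T_m$ be the Chebyshev polynomial, defined by $T_m(\cos\phi)=\cos m\phi$. By Lemmas \ref{L:Cosine} and \ref{L:Stationary}, up to scale,
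\[ q=\frac{dx^2}{H(x)\,(T_m(x)-\lambda)},\qquad\lambda=\cos m(\sigma+\theta), \]
where $H$ is $1$, $x\pm1$, or $x^2-1$.

Suppose that $H=x^2-1$. Since
\[ \frac{(dT_m)^2}{T_m^2-1}=\frac{m^2dx^2}{x^2-1}, \]
the differential $q$ is the pullback by $T_m$ of a differential in $\cQ(-1^4)$. This is excluded because $(X,\omega)$ is nonarithmetic.

So $\epsilon:=\deg H$ is $0$ or $1$. Put $\lambda=s^{-m}$ and rescale $x$ by $s$. Up to scale, $q$ becomes
\[ q_s=\frac{dx^2}{(x\pm s)^\epsilon\,\big(s^mT_m(x/s)-1\big)}. \]
This is a holomorphic family in a single stratum over the connected set $\{s\in\bC:s^{2m}\ne1\}$. For an open set of $s$ it lies on the Teichm\"uller curve of $(X,\omega)$, which is a closed algebraic subset of the projectivized stratum. Hence it does so for all $s$.

Taking $s=0$, we find that $(X,\omega)$ is affinely equivalent to the form $dx/y$ on $y^2=x^\epsilon(x^m-1)$. This surface is the double regular $m$-gon if $\epsilon=0$ and the regular $2m$-gon if $\epsilon=1$ (see \cite{V,Lo}).
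\end{proof}

\section{The classification - Proof of Theorems \ref{T:Main}, \ref{T:H4}, and \ref{T:GenusZero}}

In genus $g$, the double regular $k$-gon occurs for $k\in\{2g+1,2g+2\}$ and the regular $k$-gon for $k\in\{4g,4g+2\}$. In each case the trace field has degree $\frac12\phi(k)$, where $\phi$ is Euler's function.

\begin{proof}[Proof of Theorem \ref{T:Main} and Corollary \ref{C:Main}]
Since $g\ge3$, we have $d\ge3$, and the hypothesis on the degree makes $(X,\omega)$ nonarithmetic. By Propositions \ref{P:Components} and \ref{P:Polygons} it is affinely equivalent to one of the four surfaces just listed. The value $k=2g+2$ is excluded because $\frac12\phi(2g+2)\le\frac{g+1}2$.

For the corollary, note that $\phi(2g+1)=\phi(4g+2)$ equals $2g$ exactly when $2g+1$ is prime. Likewise $\phi(4g)=2g$ exactly when $g$ is a power of two.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:H4}]
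By Nguyen-Wright \cite{NW}, every orbit in $\cH^{hyp}(4)$ is closed or dense. By Gutkin-Judge \cite{GJ}, an arithmetic Veech surface is affinely equivalent to a square-tiled surface. By Propositions \ref{P:Components} and \ref{P:Polygons}, a nonarithmetic one is affinely equivalent to a regular or double regular polygon. Those lying in $\cH^{hyp}(4)$ have $k=7$ and $k=12$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:GenusZero}]
Since $d\ge3$, the genus is at least three, so $(X,\omega)$ is nonarithmetic. By Propositions \ref{P:Strata} and \ref{P:Polygons} it is affinely equivalent to a regular or double regular polygon. It therefore lies in a hyperelliptic component, and Corollary \ref{C:Main} applies.
\end{proof}

\end{document}
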